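\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BHT}{\mathrm{BHT}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Uniform bounds by a monotonicity formula]{Uniform bounds for the bilinear Hilbert transform by a monotonicity formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of the theorem of Uraltsev and Warchalski that the operators $\BHT_\beta$ map $L^{p_1}\times L^{p_2}$ to $L^p$, uniformly in $\beta\in(0,1]$, whenever $1<p_1,p_2<\infty$ and $p>\frac23$. The proof uses no tiles, trees, outer measures or multi-frequency decompositions. We add the averaged Gaussian spectrograms of the three functions in the dual form, and we integrate a convex function of the sum over the phase plane. This integral decreases as the window widens. Its derivative, together with that of one companion quantity, controls the part of the form lying over a level set of the sum.
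\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

For $\beta\in(0,1]$ and Schwartz functions $f_1,f_2$ on $\R$, consider the bilinear Hilbert transform
\[
\BHT_\beta[f_1,f_2](x):=\mathrm{p.v.}\int_\R f_1(x-t)f_2(x+\beta t)\frac{\dd t}{t}.
\]
Our subject is the inequality
\begin{equation}\label{eq:main}
\|\BHT_\beta[f_1,f_2]\|_{L^p}\le C\|f_1\|_{L^{p_1}}\|f_2\|_{L^{p_2}},\qquad \frac1p=\frac1{p_1}+\frac1{p_2},
\end{equation}
with a constant that does not depend on $\beta$. The question of uniformity goes back to Calder\'on's first commutator, which is an average of bilinear Hilbert transforms over the parameter.

Lacey and Thiele \cite{LT1,LT2} proved \eqref{eq:main} for each fixed $\beta$ when $p_1,p_2>1$ and $\frac23<p<\infty$. The first uniform estimate, of weak type, is due to Thiele \cite{Th}. Grafakos and Li \cite{GL} obtained uniform bounds for $2<p_1,p_2,p'<\infty$, and Li \cite{Li} for $1<p_1,p_2<2$, $p>\frac23$. Oberlin and Thiele \cite{OT} settled a Walsh model. The following theorem is due to Uraltsev and Warchalski \cite{UW}.

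\begin{theorem}\label{thm:main}
Let $p_1,p_2\in(1,\infty)$ and $p>\frac23$, where $p^{-1}=p_1^{-1}+p_2^{-1}$. There is a constant $C=C(p_1,p_2)$ such that \eqref{eq:main} holds for all $\beta\in(0,1]$ and all Schwartz functions $f_1,f_2$.
\end{theorem}

We prove this by calculus with Gaussians. The only outside results that we use are Plancherel's theorem, the weak type $(1,1)$ bound for the Hardy--Littlewood maximal function, and bilinear Marcinkiewicz interpolation. No bound for $\BHT_\beta$ or for Carleson's operator is assumed.

\subsection{Other proofs and related methods}

The proof in \cite{UW} uses iterated outer Lebesgue spaces and relies on \cite{Li} and on the embedding theorem of \cite{AU}. Two further proofs have appeared. Di Plinio \cite{DP} combines the phase plane analysis of Muscalu, Tao and Thiele \cite{MTT} with a multi-frequency Calder\'on--Zygmund decomposition, and he treats a whole class of multipliers. Alves and Grafakos \cite{AG} combine wave packets with a selection based on convolution averages, and they reach all $p>\frac12$. We do not recover either extension.

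Our strategy is borrowed from OpenAI's work on the triangular Hilbert transform \cite{OAI}. There a convex energy, formed from several inputs at once, is differentiated along a Gaussian flow, and its dissipation controls the form. Li, Liu, Wang and Wu \cite{LLWW} extend that method to the open H\"older range. They let one input depend on the scale, as we shall do. By \cite[Appendix B]{KTZ}, bounds for the triangular form yield uniform bounds for $\BHT_\beta$ with $p>1$. The energies in \cite{OAI,LLWW} are traces of functions of matrices. Ours are scalar, and they also reach $p\le1$.

Several other ingredients have precedents. Telescoping identities for singular forms appear in \cite{Ko}, and with Gaussians in \cite{Du}. Heat flow monotonicity is a familiar tool \cite{BCCT}. The integration by parts in frequency in Lemma \ref{lem:transport} is a variant of Carlen's identity \cite{Ca}, and our local frequency is a variant of the reassigned frequency of signal analysis \cite{AF}. Averaging over many short windows, as in \eqref{eq:rho}, is a feature of the sizes in \cite{GL,MTT}. The need for a separate bilinear estimate on the two functions with short windows is stressed in \cite{UW}. The use of exceptional sets is standard; see \cite{Th2}.

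\subsection{Wave packets and modulation symmetry}\label{sec:defs}

Set
\[
h_1:=1,\qquad h_2:=\beta,\qquad h_3:=\frac{\beta}{1+\beta}.
\]
The product $f_1(x-t)f_2(x+\beta t)\overline{f_3(x)}$ does not change when each $f_j(y)$ is multiplied by $e^{i\eta y/h_j}$. This dictates the choice of wave packets.

Fix $0<s_0<s_1$. Call a measurable function $f(y,s)$ on $\R\times[s_0,s_1]$ \emph{admissible} if it is $C^1$ in $s$, and $f$ and $\partial_sf$ are bounded with bounded support. Let $\gamma_s(y):=(2\pi s)^{-1/2}e^{-y^2/2s}$, and write $r:=\sqrt s$ throughout. For admissible $f_1,f_2,f_3$ define
\begin{equation}\label{eq:v}
v_j(x,\eta,s):=\int f_j(x+h_jy,s)e^{-i\eta y}\gamma_s(y)\dd y
=\frac1{2\pi}\int\widehat{f_j}(\xi_j,s)e^{-sa_j^2/2}e^{ix\xi_j}\dd\xi_j ,
\end{equation}
where $a_j:=h_j\xi_j-\eta$. The \emph{mass} of the triple is
\begin{equation}\label{eq:rho}
\rho:=\rho_1+\rho_2+\rho_3,\qquad \rho_j:=\E_j|v_j|^2,\qquad \E_jF:=F*\gamma_{(10-h_j^2)s},
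\end{equation}
with convolution in $x$. The second and third functions are also combined in
\begin{equation}\label{eq:w}
w(x,\eta,s):=\int v_2(x+(1+\beta)t,\eta,s)\,\overline{v_3(x+t,\eta,s)}\,\gamma_s(t)\dd t .
\end{equation}
A dot marks the part of an $s$-derivative that falls on the inputs. Thus $\dot v_j$ is \eqref{eq:v} with $\partial_sf_j$ in place of $f_j$, and $\dot\rho:=2\sum_j\E_j\re(\overline{v_j}\dot v_j)$. Likewise $\dot w$ is the sum of the two integrals obtained from \eqref{eq:w} by putting a dot on $v_2$ or on $v_3$.

In Section \ref{sec:rep} we construct an odd Schwartz function $\phi=\phi^\beta$, with dilates $\phi_r:=r^{-1}\phi(\cdot/r)$, such that
\[
T[f_1,f_2](x):=\int_{s_0}^{s_1}\int f_1(x-t)f_2(x+\beta t)\phi_r(t)\dd t\,\frac{\dd s}s
\]
is a smooth truncation of a multiple of $\BHT_\beta$. We also construct a function $\cT(x,\eta,s)$, linear in $f_1,f_2,\overline{f_3}$, such that
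\begin{equation}\label{eq:rep}
\begin{aligned}
\Lambda(f_1,f_2,f_3)&:=\int_{s_0}^{s_1}\iint f_1(x-t,s)f_2(x+\beta t,s)\overline{f_3(x,s)}\phi_r(t)\dd t\dd x\,\frac{\dd s}s\\
&\phantom{:}=\int\cT\,\frac{\dd\mu}{s}.
\end{aligned}
\end{equation}
Here $\dd\mu:=r\dd x\dd\eta\dd s$ on $\R^2\times[s_0,s_1]$. For inputs independent of $s$ we have $\Lambda=\int T[f_1,f_2]\overline{f_3}$.

\subsection{Outline of the argument}

The main step is an estimate on one level set of the mass. It does the work of tree selection, of the Bessel inequality and of the single tree estimate.

\begin{theorem}\label{thm:level}
For admissible $f_1,f_2,f_3$ we have
\[
\int_{\{4\le\rho\le17\}}|\cT|\frac{\dd\mu}s\lesssim
\cB:=\sup_{s}\ r\iint_{\{\rho>1\}}\rho\dd x\dd\eta+\int_{\{\rho>1\}}\bigl(|\dot\rho|+|\dot w|\bigr)\dd\mu ,
\]
with an absolute implicit constant.
\end{theorem}

To prove it we attach to each point a local frequency $N=\partial_\eta\rho/(2s\rho)$, and a variance $V$ that measures how far the inputs are from oscillating at that frequency. We bound $|\cT|/s$ by $V$ and by the square of a derivative $W$ of $w$. Then we show that $V$ and $|W|^2$ are dissipated by two explicit functionals.

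Only the region $\rho>1$ enters $\cB$. Hence an input whose own mass is at most $\frac12$ costs nothing in the first term, however large its $L^2$ norm is. This is what takes us below $L^2$. Summing over the levels gives the next result, in which $M$ is the uncentered maximal operator.

\begin{theorem}\label{thm:restricted}
Let $\alpha_1,\alpha_2\in(0,1)$ and $\alpha_3:=1-\alpha_1-\alpha_2>-\frac12$. Let $C_0\ge1$ and $m_1,m_2,m_3>0$, and let $F_1,F_2,F_3$ be bounded measurable sets with
\begin{equation}\label{eq:sets}
|F_j|\le m_j,\qquad M\1_{F_l}\le C_0\frac{m_l}{m_j}\ \text{ on }F_j\qquad(1\le j,l\le3).
\end{equation}
If the functions $f_j$ are independent of $s$ and $|f_j|\le\1_{F_j}$, then
\[
|\Lambda(f_1,f_2,f_3)|\le C(C_0,\alpha_1,\alpha_2)\,m_1^{\alpha_1}m_2^{\alpha_2}m_3^{\alpha_3}.
\]
\end{theorem}

We need the following case of the multilinear Marcinkiewicz theorem; see \cite{GLLZ} or \cite[Section 7.2]{Gr}. Suppose that a bilinear operator $T$ on simple functions satisfies
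\[
\|T[\1_{E_1},\1_{E_2}]\|_{L^{p,\infty}}\le A|E_1|^{1/p_1}|E_2|^{1/p_2},\qquad p^{-1}=p_1^{-1}+p_2^{-1},
\]
for all sets of finite measure, at three non-collinear points $(p_1^{-1},p_2^{-1})$ of $(0,1)^2$. Then the strong bound $L^{p_1}\times L^{p_2}\to L^p$ holds at each interior point of the triangle that they span. Its constant is at most $A$ times a function of the exponents.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\alpha_j=1/p_j$ for $j=1,2$. Fix a bounded interval $I$, and let $A$ be the best constant in
\begin{equation}\label{eq:rwt}
\|T[f_1,f_2]\|_{L^{p,\infty}}\le A|E_1|^{\alpha_1}|E_2|^{\alpha_2},\qquad |f_j|\le\1_{E_j},\quad E_j\subset I .
\end{equation}
The kernel of $T$ is bounded and integrable. So $A$ is finite for $p\ge1$, by the inequalities of Minkowski and H\"older. It is also finite for $p<1$, because $T[f_1,f_2]$ is supported in $I$ and has $L^1$ norm at most $|E_1||E_2|$ times the supremum of the kernel.

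Given such $f_1,f_2$ and $\lambda>0$, put $E_3:=\{|T[f_1,f_2]|>\lambda\}$ and $m_j:=|E_j|$. We may assume that all $m_j$ are positive. Set
\[
X:=\lambda m_3^{1/p}m_1^{-\alpha_1}m_2^{-\alpha_2},\qquad \alpha:=\min(\alpha_1,\alpha_2),
\]
and fix $\varepsilon\in(0,\frac14]$ with $3\cdot4^{1/p}\varepsilon^\alpha\le\frac12$. Let $F_j$ be the part of $E_j$ on which $M\1_{E_l}\le C_0m_l/m_j$ for all $l$. If $C_0$ is large in terms of $\varepsilon$, the maximal theorem gives $|E_j\setminus F_j|\le\varepsilon m_j$. With $f_j':=f_j\1_{F_j}$, write
\[
T[f_1,f_2]=T[f_1',f_2']+T[f_1-f_1',f_2]+T[f_1',f_2-f_2'] .
\]
At each point of $F_3$ one of these terms exceeds $\lambda/3$ in modulus. For the first term we apply Theorem \ref{thm:restricted}, with $f_3$ equal to the phase of the term on the subset of $F_3$ in question and to zero elsewhere. For the other two we apply \eqref{eq:rwt}. After division by $m_3$ we obtain
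\[
\tfrac34\le1-\varepsilon\le 3C/X+2\,(3A\varepsilon^\alpha/X)^p ,
\]
where $C$ is the constant of Theorem \ref{thm:restricted}. Hence $X\le\max(12C,A/2)$. Taking the supremum over $f_1,f_2,\lambda$ gives $A\le12C$.

This bound is independent of $I,\beta,s_0,s_1$. By Fatou's lemma, \eqref{eq:rwt} extends to all sets of finite measure. The range of exponents is open, so interpolation gives the strong bound for $T$ on simple functions. Pointwise approximation and Fatou's lemma extend it to Schwartz functions. Finally let $s_0\to0$ and $s_1\to\infty$, and use Proposition \ref{prop:rep} and Fatou's lemma once more.
\end{proof}

\subsection{Structure of the paper}

Section \ref{sec:rep} constructs $\cT$ and bounds it pointwise. Section \ref{sec:space} introduces the local frequency and computes the evolution of the mass. Section \ref{sec:level} proves Theorem \ref{thm:level}, and Section \ref{sec:sum} deduces Theorem \ref{thm:restricted}.

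\subsection{Notation}

We use $\widehat f(\xi)=\int f(y)e^{-iy\xi}\dd y$. Subscripts $x,\eta,s$ on $\rho,J,Q,N$ denote partial derivatives. The constants in $\lesssim$ and $O(\cdot)$ never depend on $\beta,s_0,s_1$ or on the functions. They are absolute in Sections \ref{sec:rep}--\ref{sec:level}, and may depend on $C_0,\alpha_1,\alpha_2$ in Section \ref{sec:sum}. The operator $P_j:=-ih_j\partial_x-\eta$ has symbol $a_j$. By Plancherel's theorem in $\eta$,
\begin{equation}\label{eq:planch}
r\int|v_j|^2\dd\eta=\sqrt\pi\,|f_j|^2*\gamma_{h_j^2s/2},
\qquad
r\iint\rho\dd x\dd\eta=\sqrt\pi\sum_j\|f_j(\cdot,s)\|_{L^2}^2 .
\end{equation}

\section{Wave packet representation}\label{sec:rep}

Put $\kappa:=(1+\beta)\xi_2-\xi_3$, so that $a_2-a_3=h_3\kappa$. For symbols $q$ of polynomial growth, write
\begin{align*}
[q]&:=\frac1{2\pi}\int q(\xi_1)\,\widehat{f_1}(\xi_1)\,e^{-sa_1^2}e^{ix\xi_1}\dd\xi_1,\\
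\{q\}&:=\frac1{(2\pi)^2}\iint q(\xi_2,\xi_3)\,\widehat{f_2}(\xi_2)\overline{\widehat{f_3}(\xi_3)}\,e^{-s(a_2^2+a_3^2+\kappa^2)/2}e^{ix(\xi_2-\xi_3)}\dd\xi_2\dd\xi_3 .
\end{align*}
The inputs are evaluated at scale $s$, and $q$ may depend on $(x,\eta,s)$. Then $w=\{1\}$, and we set
\[
W:=\{\kappa\}.
\]
Define $\cT$ by expanding the symbol
\begin{equation}\label{eq:symbol}
r\kappa\sum_\pm\bigl(e^{\pm ira_1}-e^{\pm ira_2}\bigr)\bigl(e^{\mp ira_1}-e^{\mp ira_3}\bigr)
\end{equation}
into products $q(\xi_1)q'(\xi_2,\xi_3)$ and replacing each product by $[q]\{q'\}$.

Fix a point $(x,\eta,s)$ and a real number $N$, and put
\begin{equation}\label{eq:V}
b_j:=a_j-N,\qquad V:=\sum_j\E_j|(P_j-N)v_j|^2 .
\end{equation}
The number $N$ is held constant in the average $\E_j$.

\begin{lemma}\label{lem:avg}
Let $X_0:=\sqrt\rho$ and $X_1:=\sqrt V$. For $\epsilon,\epsilon_j\in\{0,1\}$ and $|y_j|\le r$,
\[
\bigl|[b_1^{\epsilon_1}e^{iy_1b_1}]\bigr|\lesssim X_{\epsilon_1},\qquad
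\bigl|\{(r\kappa)^\epsilon b_2^{\epsilon_2}b_3^{\epsilon_3}e^{iy_2b_2+iy_3b_3}\}\bigr|\lesssim X_{\epsilon_2}X_{\epsilon_3}.
\]
\end{lemma}

\begin{proof}
Let $u_j:=(P_j-N)^{\epsilon_j}v_j$. Up to unimodular factors, the two brackets equal
\[
\int u_1(x+y_1+t)e^{-i\eta t}\gamma_s(t)\dd t
\]
and
\[
\int u_2(x+h_2y_2+(1+\beta)t)\,\overline{u_3(x-h_3y_3+t)}\,(r\partial_t)^\epsilon\gamma_s(t)\dd t .
\]
Apply Cauchy--Schwarz. A translate by at most $r$ of a dilate, by a factor in $[1,2]$, of $(1+|t|/r)\gamma_s(t)$ is $O(\gamma_{9s})$. Moreover $\gamma_{9s}\lesssim\gamma_{(10-h_j^2)s}$. So each $u_j$ contributes at most a constant times $(\E_j|u_j|^2)^{1/2}$.
\end{proof}

In particular $|\cT|\lesssim\rho^{3/2}$. Since $\rho$ is bounded, \eqref{eq:planch} shows that $\cT$ is integrable.

\begin{proposition}\label{prop:rep}
There is an odd function $\phi$, in a bounded subset of the Schwartz space independent of $\beta$, for which \eqref{eq:rep} holds. For Schwartz functions $f_1,f_2$ we have $T[f_1,f_2]\to C_\beta\BHT_\beta[f_1,f_2]$ pointwise as $s_0\to0$ and $s_1\to\infty$, where $|C_\beta|\gtrsim1$.
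\end{proposition}

\begin{proof}
Integrating $\cT$ in $x$ restricts the frequencies to $\xi_3=\xi_1+\xi_2$. On this plane put $\tau:=\xi_1-\beta\xi_2$, and let $\vartheta:=1-h_3\in[\frac12,1)$. Then
\[
\kappa=-\tau,\qquad a_1-a_2=\tau,\qquad a_1-a_3=\vartheta\tau,\qquad a_2-a_3=-h_3\tau .
\]
So \eqref{eq:symbol} depends only on $r\tau$. Completing the square in $\eta$ gives
\[
r\int e^{-s(2a_1^2+a_2^2+a_3^2+\kappa^2)/2}\dd\eta=\sqrt{\pi/2}\,e^{-cs\tau^2},\qquad
c:=\frac12+\frac{2+2\vartheta^2+h_3^2}{8}\in[\tfrac12,1].
\]
Therefore
\[
r\iint\cT\dd x\dd\eta=\frac1{(2\pi)^2}\iint\widehat{f_1}(\xi_1)\widehat{f_2}(\xi_2)\overline{\widehat{f_3}(\xi_1+\xi_2)}\,\widehat\phi(r\tau)\dd\xi_1\dd\xi_2 ,
\]
where
\[
\widehat\phi(\tau):=-\sqrt{2\pi}\,\tau\bigl(1-\cos(\tau)-\cos(\vartheta\tau)+\cos(h_3\tau)\bigr)e^{-c\tau^2}.
\]
This is \eqref{eq:rep} on the Fourier side.

The kernel of $T$ is $\frac2t\int_{|t|/\sqrt{s_1}}^{|t|/\sqrt{s_0}}\phi$. Pairing $t$ with $-t$ and using dominated convergence, we obtain the stated limit with $C_\beta=2\int_0^\infty\phi$. Finally,
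\[
|C_\beta|=\frac1\pi\Bigl|\int\widehat\phi(\tau)\frac{\dd\tau}\tau\Bigr|
=\sqrt{2/c}\,\bigl(1-e^{-\vartheta^2/4c}+e^{-h_3^2/4c}-e^{-1/4c}\bigr)\ge1-e^{-1/16}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:pointwise}
At every point and for every real $N$ we have $|\cT|/s\lesssim\sqrt V\,|W|+\sqrt\rho\,V$.
\end{lemma}

\begin{proof}
The symbol \eqref{eq:symbol} is unchanged when each $a_j$ is replaced by $b_j$. Put
\[
\Delta_j^\pm:=e^{\pm irb_j}-1=i\int_0^{\pm r}b_je^{iyb_j}\dd y .
\]
Then \eqref{eq:symbol} equals $r\kappa\sum_\pm(\Delta_1^\pm-\Delta_2^\pm)(\Delta_1^\mp-\Delta_3^\mp)$. Since $\Delta_1^+\Delta_1^-=-\Delta_1^+-\Delta_1^-$,
\[
\cT=\sum_\pm\Bigl(-[\Delta_1^++\Delta_1^-]\,rW-[\Delta_1^\pm]\{r\kappa\Delta_3^\mp\}-[\Delta_1^\mp]\{r\kappa\Delta_2^\pm\}+[1]\{r\kappa\Delta_2^\pm\Delta_3^\mp\}\Bigr).
\]
By Lemma \ref{lem:avg}, the first term is $O(s\sqrt V|W|)$ and the others are $O(s\sqrt\rho\,V)$.
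\end{proof}

\section{Local frequency on the time-frequency-scale space}\label{sec:space}

Define
\[
J:=\sum_j\E_j\re(\overline{v_j}P_jv_j),\qquad K:=\sum_j\E_j|P_jv_j|^2,\qquad Q:=\sum_jh_j^2\rho_j .
\]
Where $\rho>0$ we make, from now on, the choice
\[
N:=J/\rho
\]
in \eqref{eq:V}. It minimizes $V$, and $V=K-N^2\rho$. We also introduce the vector field
\[
\cL:=\partial_s+\frac N{2s}\partial_\eta .
\]
For inputs $f_j(y)=e^{i\xi y/h_j}$ one would have $\eta+N=\xi$ and $V=0$, and $\cL$ would be tangent to the curves $r(\eta-\xi)=\mathrm{const}$. Thus $\eta+N$ plays the role of the top frequency of a tree, and $\cL$ differentiates along the tree.

The set $\{\rho\ge1\}$ is compact in $\R^2\times[s_0,s_1]$. Indeed, $\rho\to0$ uniformly as $|x|\to\infty$, by the first formula in \eqref{eq:v}. The same holds as $|\eta|\to\infty$, by the second formula and the Riemann--Lebesgue lemma, which is uniform on the compact set $\{f_j(\cdot,s)\}_s\subset L^1$. All our integrations by parts take place on $\{\rho\ge1\}$, so there are no boundary terms.

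\begin{lemma}\label{lem:transport}
Where $\rho>0$ we have
\begin{gather}
\rho_\eta=2sN\rho,\qquad \cL\rho=5\rho_{xx}-V+\dot\rho,\qquad \frac{1+N_\eta}{2s}=\frac{V-Q_{xx}/4}{\rho},\label{eq:evol}\\
|Q_x|\le2\sqrt{\rho V}.\label{eq:Q}
\end{gather}
If $B(x,\eta,s)$ is $C^1$ and vanishes where $\rho<1$, then
\begin{equation}\label{eq:transport}
\frac{\mathrm d}{\mathrm ds}\Bigl(r\iint B\dd x\dd\eta\Bigr)=r\iint\Bigl(\cL B+B\,\frac{V-Q_{xx}/4}{\rho}\Bigr)\dd x\dd\eta .
\end{equation}
\end{lemma}

\begin{proof}
Drop the index $j$. By \eqref{eq:v}, $\partial_\eta v=sPv$ and $\partial_sv=-\frac12P^2v+\dot v$. The rule $h\partial_x(F\overline G)=i(PF\cdot\overline G-F\cdot\overline{PG})$ gives
\[
h\partial_x|v|^2=-2\im(\overline vPv),\qquad h^2\partial_x^2|v|^2=2|Pv|^2-2\re(\overline vP^2v).
\]
Together with $\partial_\eta(Pv)=sP^2v-v$, these identities yield
\begin{align*}
\partial_s|v|^2&=\tfrac12h^2\partial_x^2|v|^2-|Pv|^2+2\re(\overline v\dot v),\\
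\partial_\eta|v|^2&=2s\re(\overline vPv),\\
\partial_\eta\re(\overline vPv)&=2s|Pv|^2-\tfrac s2h^2\partial_x^2|v|^2-|v|^2 .
\end{align*}
Apply $\E_j$ and sum over $j$. As $\partial_s\gamma_{(10-h^2)s}=\frac12(10-h^2)\gamma''_{(10-h^2)s}$, we get
\[
\rho_s=5\rho_{xx}-K+\dot\rho,\qquad \rho_\eta=2sJ,\qquad J_\eta=2sK-\tfrac s2Q_{xx}-\rho .
\]
Now \eqref{eq:evol} follows from $V=K-N^2\rho$ and $N_\eta=J_\eta/\rho-2sN^2$. Next,
\[
Q_x=-2\sum_jh_j\E_j\im\bigl(\overline{v_j}(P_j-N)v_j\bigr),
\]
which gives \eqref{eq:Q} by Cauchy--Schwarz. Finally, the left side of \eqref{eq:transport} is $r\iint(\partial_sB+B/2s)$. Add to it $r\iint\partial_\eta(NB)/2s=0$ and use \eqref{eq:evol}.
\end{proof}

\section{The single level estimate}\label{sec:level}

\subsection{Dissipation: the linear case}

Put
\[
\cD:=\1_{\{\rho>2\}}\,\rho^{-3/2}\bigl(\rho V+\rho_x^2\bigr).
\]

\begin{proposition}\label{prop:linear}
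We have $\int\cD\dd\mu\lesssim\cB$.
\end{proposition}

\begin{proof}
Let $\Phi(\rho):=(\sqrt\rho-1)_+^2$ and $\theta(\rho):=\Phi(\rho)/\rho$. The function $\Phi'$ is Lipschitz. For $\rho>1$,
\[
\Phi'=1-\rho^{-1/2},\qquad\theta'=\rho^{-3/2}(1-\rho^{-1/2}),\qquad\Phi'-\theta=\rho\theta',\qquad\Phi''=\tfrac12\rho^{-3/2}\ge\tfrac12\theta' .
\]
Apply \eqref{eq:transport} to $B=\Phi(\rho)$ and integrate by parts in $x$:
\begin{align*}
\frac{\mathrm d}{\mathrm ds}\Bigl(r\iint\Phi(\rho)\Bigr)
&=r\iint\Bigl(\Phi'\cdot(5\rho_{xx}-V+\dot\rho)+\theta\cdot(V-\tfrac14Q_{xx})\Bigr)\\
&=r\iint\Bigl(-5\Phi''\rho_x^2-\theta'\rho V+\tfrac14\theta'\rho_xQ_x+\Phi'\dot\rho\Bigr).
\end{align*}
By \eqref{eq:Q}, $\frac14|\rho_xQ_x|\le\frac12\rho V+\frac18\rho_x^2$. We obtain the monotonicity formula
\[
\frac{\mathrm d}{\mathrm ds}\Bigl(r\iint\Phi(\rho)\Bigr)\le
-r\iint\theta'\cdot\bigl(2\rho_x^2+\tfrac12\rho V\bigr)+r\iint_{\{\rho>1\}}|\dot\rho| .
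\]
Integrate over $[s_0,s_1]$. It remains to note that $0\le\Phi(\rho)\le\rho\1_{\{\rho>1\}}$, that $\theta'\ge0$, and that $\theta'\gtrsim\rho^{-3/2}$ for $\rho>2$.
\end{proof}

\subsection{Dissipation: the bilinear case}

\begin{proposition}\label{prop:bilinear}
We have $\int_{\{\rho\ge4\}}\rho^{-3/2}|W|^2\dd\mu\lesssim\cB$.
\end{proposition}

\begin{proof}
We apply \eqref{eq:transport} to $g(\rho)|w|^2$ for a suitable weight $g$. By Lemma \ref{lem:avg},
\begin{equation}\label{eq:sizes}
|w|\lesssim\rho,\qquad|\{b_2\}|+|\{b_3\}|\lesssim\sqrt{\rho V},\qquad|\{b_2b_3\}|\lesssim V .
\end{equation}
For a polynomial $q$ in $\xi_2,\xi_3$ whose coefficients depend smoothly on $x,\eta$, the definition of the bracket gives
\[
-i\partial_x\{q\}=\{(\xi_2-\xi_3)q-i\partial_xq\},\qquad
\partial_\eta\{q\}=\{s(a_2+a_3)q+\partial_\eta q\}.
\]
The symbols satisfy
\begin{equation}\label{eq:alg}
\begin{gathered}
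b_2-b_3=h_3\kappa,\qquad \xi_2-\xi_3+\eta+N=\kappa-b_2,\\
(\kappa-b_2)(\kappa+b_3)+b_2b_3=\frac{\kappa^2}{1+\beta}.
\end{gathered}
\end{equation}

\smallskip
\emph{Step 1: derivatives in space.}
Put
\[
H:=\re(\overline w\{\kappa^2\}),\qquad Z:=W+\{b_3\},\qquad Y:=\im(\overline wZ),\qquad\nabla:=-i\partial_x+\eta+N .
\]
By \eqref{eq:alg},
\[
\nabla w=W-\{b_2\},\qquad\nabla Z=\{(\kappa-b_2)(\kappa+b_3)\}+iN_xw .
\]
The last term does not contribute to $\re(\overline w\,\nabla Z)$, because $N_x$ is real. Also $\re(\overline w\,\nabla Z)=\partial_xY+\re(\overline{\nabla w}\,Z)$. Hence \eqref{eq:alg} and \eqref{eq:sizes} give
\begin{equation}\label{eq:H}
\frac H{1+\beta}=\partial_xY+\re(\overline{\nabla w}\,Z)+\re(\overline w\{b_2b_3\})\ge\partial_xY+\tfrac12|W|^2-C\rho V .
\end{equation}
Since $\partial_x|w|^2=-2\im(\overline w\,\nabla w)$, we also have
\begin{equation}\label{eq:Y}
|Y|+\bigl|\partial_x|w|^2\bigr|\lesssim\rho\bigl(|W|+\sqrt{\rho V}\bigr).
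\end{equation}

\smallskip
\emph{Step 2: derivatives in scale and frequency.}
Put $U:=\frac12\{b_2+b_3\}$ and $G:=\re(\overline wU)$. We use
\[
a_2^2+a_3^2=2a_2a_3+h_3^2\kappa^2,\qquad(b_2+b_3)^2=4b_2b_3+h_3^2\kappa^2,\qquad\partial_\eta b_j=-(1+N_\eta).
\]
These give
\begin{align*}
\frac{\partial_\eta w}{2s}&=Nw+U,\\
\partial_sw&=-N^2w-2NU-\{b_2b_3\}-\frac{1+h_3^2}2\{\kappa^2\}+\dot w,\\
\frac{\partial_\eta U}{2s}&=NU+\{b_2b_3\}+\frac{h_3^2}4\{\kappa^2\}-\frac{1+N_\eta}{2s}\,w .
\end{align*}
Together with \eqref{eq:evol} and \eqref{eq:sizes}, they imply
\begin{align}
\cL|w|^2&=-2NG-(1+h_3^2)H+O(\rho V+\rho|\dot w|),\label{eq:Lw}\\
\frac{\partial_\eta G}{2s}&=2NG+\frac{h_3^2}4H+\frac{|w|^2Q_{xx}}{4\rho}+O(\rho V).\label{eq:G}
\end{align}
The term $NG$ is only linear in $\sqrt V$, so it cannot be treated as an error. We cancel it with a derivative in $\eta$.

\smallskip
\emph{Step 3: the weight.}
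Let $z:=(1-2/\rho)_+$, and define functions of $\rho$ by
\[
\psi:=\rho^{-3/2}z^4,\qquad
g:=\psi+\tfrac12\rho\psi'=\rho^{-3/2}\bigl(\tfrac14z^4+2z^3(1-z)\bigr),\qquad
g_1:=(1+h_3^2)g-\tfrac14h_3^2\psi .
\]
They are $C^2$ and vanish for $\rho\le2$. We have $\psi\le4g$, so that $g\le g_1\le2g$. Moreover
\begin{equation}\label{eq:weights}
\begin{gathered}
\tfrac14\rho^{-3/2}z^3\le g\le2\rho^{-3/2}z^3,\\
\rho\bigl(|g'|+|g_1'|+|\psi'|\bigr)\lesssim\rho^{-3/2}z^2,\qquad\rho^2|g''|\lesssim\rho^{-3/2}z .
\end{gathered}
\end{equation}
Apply \eqref{eq:transport} to $B=g|w|^2$, and add to the right side the vanishing integral $r\iint\partial_\eta(\psi G)/2s$. By \eqref{eq:Lw}, \eqref{eq:G} and $\rho_\eta=2sN\rho$, the coefficient of $NG$ is $-2g+\rho\psi'+2\psi=0$. Writing $S:=\1_{\{\rho>2\}}(|\dot\rho|+|\dot w|)$, we are left with
\[
\frac{\mathrm d}{\mathrm ds}\Bigl(r\iint g|w|^2\Bigr)
=r\iint\Bigl(-g_1H+5g'|w|^2\rho_{xx}+\frac{\psi-g}{4\rho}|w|^2Q_{xx}+O(\cD+S)\Bigr).
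\]
By \eqref{eq:H},
\[
-g_1H\le-(1+\beta)g_1\partial_xY-\tfrac12g|W|^2+O(\cD).
\]
Integrate by parts in $x$ the three terms that contain $\partial_xY$, $\rho_{xx}$ and $Q_{xx}$. Up to constant factors they become
\[
g_1'\rho_xY,\qquad\rho_x\,\partial_x\bigl(g'|w|^2\bigr),\qquad Q_x\,\partial_x\Bigl(\frac{\psi-g}\rho|w|^2\Bigr).
\]
By \eqref{eq:Q}, \eqref{eq:sizes}, \eqref{eq:Y} and \eqref{eq:weights}, their sum is at most
\[
C\rho^{-3/2}z^2|W|\bigl(|\rho_x|+\sqrt{\rho V}\bigr)+C\cD\le\tfrac14g|W|^2+C'\cD ,
\]
where we used $z^4\le z^3$. Therefore
\[
\frac{\mathrm d}{\mathrm ds}\Bigl(r\iint g|w|^2\Bigr)\le r\iint\Bigl(-\tfrac14g|W|^2+C(\cD+S)\Bigr).
\]
Integrate over $[s_0,s_1]$. Since $0\le g|w|^2\lesssim\rho\1_{\{\rho>1\}}$, Proposition \ref{prop:linear} gives $\int g|W|^2\dd\mu\lesssim\cB$. Finally, $g\gtrsim\rho^{-3/2}$ for $\rho\ge4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}]
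On $\{4\le\rho\le17\}$, Lemma \ref{lem:pointwise} gives
\[
|\cT|/s\lesssim V+|W|^2\lesssim\cD+\rho^{-3/2}|W|^2 .
\]
Apply Propositions \ref{prop:linear} and \ref{prop:bilinear}.
\end{proof}

\section{Uniform restricted bounds}\label{sec:sum}

We now prove Theorem \ref{thm:restricted}. We may assume that the sets $F_j$ are nonempty. Choose distinct indices $k,n$ such that $m_k$ is the smallest and $m_n$ the largest of the three numbers. After a dilation, which changes $s_0$ and $s_1$, we have $m_n=1$. Let
\[
k':=n\ \text{ if }k=1,\qquad k':=5-k\ \text{ if }k\in\{2,3\},
\]
and let $k''$ be the index different from $k$ and $k'$. We shall show that
\begin{equation}\label{eq:goal}
|\Lambda(f_1,f_2,f_3)|\lesssim m_k\,m_{k''}^{1/2}\log(2/m_k).
\end{equation}

This suffices. Let $l$ be the index different from $k$ and $n$. Either $k''=l$, or $k''=n=1$. In these two cases respectively,
\[
\frac{m_km_{k''}^{1/2}}{m_1^{\alpha_1}m_2^{\alpha_2}m_3^{\alpha_3}}
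\quad\text{equals}\quad
\Bigl(\frac{m_k}{m_l}\Bigr)^{1-\alpha_k}m_l^{\frac12+\alpha_n}
\quad\text{or}\quad
\Bigl(\frac{m_k}{m_l}\Bigr)^{1-\alpha_k}m_l^{\alpha_1}.
\]
All the exponents on the right are positive, and $m_k\le m_l\le1$. So the quotient is at most a positive power of $m_k$, which absorbs the logarithm. This is the only place where the condition $p>\frac23$, that is $\alpha_3>-\frac12$, is needed.

We shall repeatedly use the following consequence of \eqref{eq:sets}:
\begin{equation}\label{eq:density}
|F_{j}\cap I|\lesssim\frac{m_{j}}{m_{j'}}|I|\qquad\text{for every interval $I$ with }\dist(I,F_{j'})\lesssim|I| .
\end{equation}

\subsection{Removing small scales from one input}

Put $(c_1,c_2,c_3):=(-1,\beta,0)$, so that $f_j$ is evaluated at $x+c_jt$ in $\Lambda$. The choice of indices ensures that
\begin{equation}\label{eq:speeds}
|c_n-c_k|\le2,\qquad|c_{k'}-c_k|\le2h_k,\qquad1\le|c_{k''}-c_k|\le2 .
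\end{equation}
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
d(y):=\max_{j\ne k}\frac{\dist(y,F_j)}{|c_j-c_k|},\qquad
\tilde f_k(y,s):=f_k(y)\chi\bigl(d(y)/r\bigr),
\]
and put $\tilde f_j:=f_j$ for $j\ne k$. These functions are admissible, and
\begin{equation}\label{eq:variation}
\int_{s_0}^{s_1}\int|\partial_s\tilde f_k|\dd y\dd s\le m_k .
\end{equation}

\begin{lemma}\label{lem:error}
We have $|\Lambda(f_1,f_2,f_3)-\Lambda(\tilde f_1,\tilde f_2,\tilde f_3)|\lesssim m_km_{k''}$.
\end{lemma}

\begin{proof}
Use the variables $y=x+c_kt$ and $t$. The integrand vanishes unless $x+c_jt\in F_j$ for all $j$, which forces $d(y)\le|t|$. Only scales $r<d(y)$ contribute to the difference. Since $|\phi_r(t)|\lesssim r/t^2$, the difference is at most a constant times
\[
\int_{F_k}\int_{|t|\ge d(y)}\1_{F_{k''}}\bigl(y+(c_{k''}-c_k)t\bigr)\frac{d(y)}{t^2}\dd t\dd y .
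\]
By \eqref{eq:speeds} we have $\dist(y,F_n)\le2d(y)$. Split the inner integral into dyadic ranges of $|t|/d(y)$ and apply \eqref{eq:density} with $j=k''$ and $j'=n$. This bounds the inner integral by $O(m_{k''})$.
\end{proof}

\subsection{Bounds on the wave packet transforms}

From now on $v_j,\rho,w,\cT$ are formed from the normalized inputs $m_j^{-1/2}\tilde f_j$. Their $L^2$ norms are at most $1$, and $\rho\le3/m_k$. Put $R(x,s):=r\int\rho\dd\eta$.

\begin{lemma}\label{lem:bounds}
Everywhere we have
\begin{equation}\label{eq:bounds}
|v_k|\lesssim\frac{m_k^{1/2}}{m_{k'}},\qquad
\rho_k\lesssim\frac{m_k}{m_{k'}},\qquad
r\int\bigl(|v_k|^2+|v_{k'}|^2\bigr)\dd\eta\lesssim\frac1{m_{k'}} .
\end{equation}
Moreover, $(R(\cdot,s)*\gamma_{10s})(y)\lesssim1$ whenever $d(y)\le2r$.
\end{lemma}

\begin{proof}
By \eqref{eq:speeds}, $\tilde f_k(\cdot,s)$ is supported within distance $4h_kr$ of $F_{k'}$ and within distance $4r$ of $F_n$. Partition $\R$ into intervals of length $h_kr$, respectively $r$, and apply \eqref{eq:density} to those that meet this support. This gives, everywhere,
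\[
|\tilde f_k|*\gamma_{h_k^2s}+|\tilde f_k|*\gamma_{h_k^2s/2}\lesssim\frac{m_k}{m_{k'}},\qquad
|\tilde f_k|*\gamma_{10s}\lesssim m_k .
\]
Since $|v_k|\le m_k^{-1/2}|\tilde f_k|*\gamma_{h_k^2s}$, we get the first bound in \eqref{eq:bounds}, and also $\E_k|v_k|\lesssim m_k^{1/2}$. The product of these two is the second bound. The third follows from \eqref{eq:planch} and $|\tilde f_j|\le1$.

Again by \eqref{eq:planch}, $R*\gamma_{10s}\lesssim\sum_jm_j^{-1}\1_{F_j}*\gamma_{20s}$. If $d(y)\le2r$, then $\dist(y,F_n)\le4r$. So each term is $O(1)$ at $y$, by \eqref{eq:density} applied to the intervals centered at $y$ of length at least $r$.
\end{proof}

\subsection{Summation over the levels}

Put $\lambda_0:=C(m_k/m_{k'})^{1/2}$, with a constant $C\ge1$ so large that $\rho_k\le\lambda_0^2/2$. For $\lambda\in2^{\mathbb Z}$ let
\[
\Omega_\lambda:=\{4\lambda^2\le\rho<16\lambda^2\},\qquad\lambda_*:=\min(\lambda,\lambda_0).
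\]
The sets $\Omega_\lambda$ partition $\{\rho>0\}$, and they are empty for $\lambda^2>1/m_k$. Outside their union $\cT$ vanishes.

Divide the $k$-th normalized input by $\lambda_*$ and the other two by $\lambda$. The mass $\rho^\lambda$ of the resulting triple satisfies
\[
\lambda^{-2}\rho\le\rho^\lambda\le\lambda^{-2}\rho+\tfrac12 .
\]
Thus $4\le\rho^\lambda\le17$ on $\Omega_\lambda$. Where $\rho^\lambda>1$ we have $2\rho>\lambda^2$ and $\rho^\lambda\le2\lambda^{-2}\rho$. So, by \eqref{eq:planch}, the first term of $\cB$ for the new triple is $O(\lambda^{-2})$.

Only the $k$-th input depends on $s$, and $\dot w=0$ if $k=1$. The rescaling therefore divides $\cT$, $\dot\rho$ and $\dot w$ by $\lambda^2\lambda_*$, $\lambda_*^2$ and $\lambda\lambda_*$ respectively. Theorem \ref{thm:level} yields
\[
\int_{\Omega_\lambda}|\cT|\frac{\dd\mu}s\lesssim
\lambda_*+\int_{\{2\rho>\lambda^2\}}\Bigl(\frac{\lambda^2}{\lambda_*}|\dot\rho|+\lambda|\dot w|\Bigr)\dd\mu .
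\]
Sum over $\lambda^2\le1/m_k$, using $\lambda_0^2\ge m_k$ and $\lambda^2/\lambda_*\le\lambda+\lambda^2/\lambda_0$. We obtain
\begin{equation}\label{eq:summed}
\int|\cT|\frac{\dd\mu}s\lesssim\lambda_0\log\frac2{m_k}
+\int\Bigl(\sqrt\rho\,\bigl(|\dot\rho|+|\dot w|\bigr)+\frac{\rho|\dot\rho|}{\lambda_0}\Bigr)\dd\mu .
\end{equation}

It remains to bound the last integral. The function $D:=m_k^{-1/2}|\partial_s\tilde f_k|*\gamma_{h_k^2s}$ does not depend on $\eta$, and $|\dot v_k|\le D$. Hence $|\dot\rho|\le2\E_k(|v_k|D)$. If $k\ne1$, then $|\dot w|$ is at most the integral \eqref{eq:w} with $D$ in place of $v_k$ and $|v_{k'}|$ in place of $v_{k'}$. Apply Cauchy--Schwarz in $\eta$ inside these averages and use the third bound in \eqref{eq:bounds}:
\[
r\int\sqrt\rho\,\bigl(|\dot\rho|+|\dot w|\bigr)\dd\eta\lesssim m_{k'}^{-1/2}\sqrt R\;\E_kD .
\]
The first bound in \eqref{eq:bounds} gives
\[
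r\int\frac{\rho|\dot\rho|}{\lambda_0}\dd\eta\lesssim\frac{m_k^{1/2}}{m_{k'}\lambda_0}\,R\;\E_kD\le m_{k'}^{-1/2}R\;\E_kD .
\]
Now $\E_kD=m_k^{-1/2}|\partial_s\tilde f_k|*\gamma_{10s}$ and $\sqrt R\le1+R$. By Fubini's theorem, the last integral in \eqref{eq:summed} is at most a constant times
\[
(m_km_{k'})^{-1/2}\int_{s_0}^{s_1}\int|\partial_s\tilde f_k(y,s)|\,\bigl(1+(R(\cdot,s)*\gamma_{10s})(y)\bigr)\dd y\dd s .
\]
The integrand vanishes unless $d(y)\le2r$. By Lemma \ref{lem:bounds} and \eqref{eq:variation}, this expression is $O((m_k/m_{k'})^{1/2})=O(\lambda_0)$.

Undoing the normalization in \eqref{eq:summed} and using \eqref{eq:rep}, we conclude that
\[
|\Lambda(\tilde f_1,\tilde f_2,\tilde f_3)|\lesssim(m_1m_2m_3)^{1/2}\lambda_0\log\frac2{m_k}\lesssim m_k\,m_{k''}^{1/2}\log\frac2{m_k}.
\]
Since $m_{k''}\le1$, Lemma \ref{lem:error} gives \eqref{eq:goal}. This proves Theorem \ref{thm:restricted}, and with it Theorem \ref{thm:main}. \qed

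\end{document}
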